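\documentclass[oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amssymb,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Free Boundaries in Subelliptic No-Sign Problems]{The Free Boundary
in No-Sign Obstacle-Type Problems for the Sub-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the free boundary of solutions to
\[
\Delta_Hu=f\chi_{\{u\ne0\}},
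\]
where $\Delta_H$ is the sub-Laplacian of a stratified group of arbitrary step
and $f$ is smooth and positive. We assume neither a sign for $u$ nor a thickness
condition on its zero set. The blow-up at each free boundary point is unique.
The regular points form a smooth noncharacteristic hypersurface, and the singular
points lie in $C^1_H$ submanifolds. Global solutions of quadratic growth are
either polynomials or convex functions of the horizontal variables. These results
continue the $C^{1,1}_H$ theory of Magnani and Minne, and extend to all stratified
groups the Euclidean theory of Caffarelli, Karp and Shahgholian. We also show that
the analogue of Schaeffer's conjecture on generic regularity fails in every
noncommutative stratified group.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the free boundary of the \emph{no-sign obstacle-type
problem}
\begin{equation}\label{eq:main}
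\Delta_Hu=f\chi_{\{u\ne0\}}
\end{equation}
in an open subset $U$ of a stratified group $\G$. The notation is explained in
Section~\ref{sec:basic}. In Euclidean space, equation \eqref{eq:main} comes from
quadrature domains and from the Pompeiu problem. Its nonnegative solutions are
those of the classical obstacle problem, whose free boundary was described by
Caffarelli \cite{Caf77,Caf98}. The sign condition was removed by Sakai
\cite{Sak91} in the plane, and by Caffarelli, Karp and Shahgholian \cite{CKS00} in
all dimensions. The singular set of sign-changing solutions was studied in
\cite{CS04}, and Chen, Feng and Li \cite{CFL22} proved that their singular
blow-ups are unique. An account of the subject is given in \cite{PSU12}.

In the Euclidean theory there are two main questions: the regularity of $u$ and the
regularity of the free boundary. In stratified groups the first was settled by
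Magnani and Minne \cite{MM22}, who proved that $u\in C^{1,1}_H$, extending
\cite{ALS13}. Here we answer the second, for smooth and positive $f$. We set
\[
\Lambda=\{u=|\nabla_hu|=0\},\qquad\Omega=U\setminus\Lambda,\qquad
F=\partial\Omega\cap U.
\]
These are the \emph{coincidence set}, its complement and the \emph{free boundary}.
The \emph{blow-ups} of $u$ at $x\in F$ are the limits, along sequences $r\to0^+$, of
\[
u_{x,r}(y)=\frac{u(x\,\delta_ry)}{f(x)\,r^2}.
\]
We write $y'\in\R^m$ for the horizontal coordinates of $y$. For a unit vector
$\nu\in\R^m$ we put $y_\nu=\langle y',\nu\rangle$ and
$h_\nu(y)=\frac12(y_\nu)_+^2$.

\begin{thm}[Structure of the free boundary]\label{thm:main}
Let $f\in C^\infty(U)$ be positive and let $u\in L^\infty_{\rm loc}(U)$ be a
distributional solution to \eqref{eq:main}. Then $u$ is locally Lipschitz and
semiconvex in the Euclidean sense, and it has a unique blow-up at every point of
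$F$. Moreover, $F$ is the disjoint union of two sets $\cR$ and $\Sigma$ with the
following properties.
\begin{enumerate}
\item At points of $\cR$ the blow-up has the form $h_\nu$. The set $\cR$ is open in
$F$ and is a $C^\infty$ noncharacteristic hypersurface. Locally, $u$ is positive on
one side of it and vanishes on the other.
\item At $x\in\Sigma$ the blow-up is a $2$-homogeneous polynomial $p_x$ with
$\Delta_Hp_x=1$. It depends continuously on $x\in\Sigma$, and
\begin{equation}\label{eq:dini}
\int_0^1\frac{|\Lambda\cap B_r(x)|}{|B_r|}\,\frac{dr}r<\infty.
\end{equation}
Unless $u$ is smooth near $x$, we have $p_x(y)=\frac12\langle Sy',y'\rangle$ with
$S\ge0$.
\item Let $x\in\Sigma$ and let $k\ge1$ be the rank of $D_h^2p_x$. Near $x$, the set
$\Sigma$ is contained in the zero set of a $C^1_H$ map into $\R^k$ with surjective
horizontal differential, and its Hausdorff dimension with respect to the
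Carnot--Carath\'eodory distance is at most $Q-k$.
\end{enumerate}
\end{thm}

Points of $\cR$ are called \emph{regular} and points of $\Sigma$ \emph{singular}.
The proof goes through a classification of \emph{global solutions}, by which we
mean solutions in all of $\G$, with $f\equiv1$ and at most quadratic growth.

\begin{thm}[Global solutions]\label{thm:global}
A global solution is either a polynomial of degree two, or has the form
$u(x)=V(x')$, where $V\ge0$ is a convex solution to $\Delta V=\chi_{\{V>0\}}$ in
$\R^m$ and $\{V=0\}$ has interior points.
\end{thm}

The functions $V$ have been classified by Eberle, Figalli and Weiss \cite{EFW25}.
Hence Theorem~\ref{thm:global} determines all global solutions in every stratified
group.

Our third result has no Euclidean counterpart. Schaeffer \cite{Sch74} conjectured
that, for generic data, the classical obstacle problem has no singular points.
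This was proved by Monneau \cite{Mon03} in the plane, and by Figalli, Ros-Oton and
Serra \cite{FRS20} up to dimension four. As soon as the group is not commutative,
singular points occur for an open set of data. In the statement, $d_G$ is the gauge
defined by the fundamental solution.

\begin{thm}[Stable singularities]\label{thm:stable}
Let $\G$ have step at least two. There exist $\lambda,R>1$ such that the following
holds in $D=\{1<d_G<R\}$. If $u\in C(\overline D)$ is a nonnegative solution to
$\Delta_Hu=\chi_{\{u>0\}}$ with
\[
|u-\lambda|\le1\ \text{ on }\{d_G=1\}\qquad\text{and}\qquad
u\le1\ \text{ on }\{d_G=R\},
\]
then $u$ has a singular free boundary point near which it is not smooth.
\end{thm}

The earlier work on subelliptic free boundaries that we know of assumes $u\ge0$.
Under this assumption, Danielli, Garofalo and Salsa \cite{DGS03} obtained optimal
regularity and nondegeneracy. The closest result to Theorem~\ref{thm:main} is due
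to Danielli, Garofalo and Petrosyan \cite{DGP07}: in groups of step two, the free
boundary of a nonnegative solution is $C^{1,\alpha}$ near points satisfying a
thickness condition. See also \cite{BG20} on the measure of the free boundary, and
\cite{Nys26} on Kolmogorov operators. We point out that our hypothesis on $f$ is
stronger than the minimal one of \cite{MM22}, and that we do not obtain a rate of
convergence at singular points.

The Euclidean proofs for \eqref{eq:main} rest on monotonicity formulas, and the
natural analogue of the Alt--Caffarelli--Friedman formula fails in stratified groups
\cite{FG25}. Following \cite{DGP07}, one would like to differentiate the equation
along right invariant vector fields. But these involve all the layers, and in step
$\iota\ge3$ the $C^{1,1}_H$ estimate only gives H\"older continuity with exponent
$2/\iota$ along the last one. Nor can $u$ be compared with its translates in the
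usual way, since \eqref{eq:main} has no comparison principle.

We overcome this by showing that $u$ is a viscosity subsolution of $\Delta_Hu=f$ at
free boundary points too (Lemma~\ref{lem:touch}). It follows that $(Yu)^+$ and
$(Y^2u)^-$ are bounded and subharmonic, up to the contribution of $f$, for every
right invariant field $Y$. The classification then comes from a competition between
two rates. When the coincidence set has small density $\theta$, the averages of the
second derivatives change by $O(\theta)$ from one scale to the next, whereas these
subharmonic functions decay by at least $c\,\theta^{1/q}$ with $q>1$. The same
functions show that the vertical derivatives of $u$ have summable oscillation over
dyadic scales. This yields an almost monotonicity formula at singular points.

Several ideas are borrowed. The viscosity approach to no-sign problems appears in
\cite{CS02}, the maximum principle for concavity functions in \cite{Kor83,ALL97},
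and the passage from a singular bound to a uniform bound for subharmonic functions
in \cite{Dom57}. We follow averaged Hessians across scales as in \cite{ALS13,MM22},
and our formula is modeled on that of Monneau \cite{Mon03}. At regular points we
adapt directional monotonicity \cite[Chapter~4]{PSU12} and polynomial iteration
\cite{Caf89,DS15}.

The paper is arranged as follows. Section~\ref{sec:basic} fixes the notation and
states the results that we use. In Section~\ref{sec:prep} we prove the touching
lemma and the Euclidean estimates. Theorem~\ref{thm:global} is proved in
Section~\ref{sec:global}. Regular and singular points are treated in
Sections~\ref{sec:reg} and~\ref{sec:sing}, and Section~\ref{sec:stable} contains
the proof of Theorem~\ref{thm:stable}.

\section{Basic facts and notation}\label{sec:basic}

Let $\G$ be a connected and simply connected Lie group with Lie algebra
$V_1\oplus\dots\oplus V_\iota$, where $[V_1,V_j]=V_{j+1}$ and $V_{\iota+1}=\{0\}$.
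We fix a graded basis of left invariant fields $X_1,\dots,X_n$, with
$X_j\in V_{d_j}$, whose first $m$ elements span $V_1$. Exponential coordinates
identify $\G$, and its Lie algebra, with $\R^n$. We write
$x=(x',x'')\in\R^m\times\R^{n-m}$, so that $(xy)'=x'+y'$. The dilations are
$\delta_rx=(r^{d_j}x_j)_j$, with generator $Z=\sum_jd_jx_j\partial_j$. The degree of
a polynomial always refers to these dilations. We assume that $Q=\sum_jd_j\ge3$,
which only excludes $\R$ and $\R^2$.

We denote by $d$ the Carnot--Carath\'eodory distance and by $B_r(x)$ its balls. We
put $B_r=B_r(0)$ and $d(x)=d(x,0)$. Then $|x'|\le d(x)$, and on bounded sets
\begin{equation}\label{eq:dist}
c|x-y|\le d(x,y)\le C|x-y|^{1/\iota}.
\end{equation}
The horizontal gradient, the horizontal Hessian and the sub-Laplacian are
\[
\nabla_hu=(X_ju)_{j\le m},\qquad D_h^2u=(X_iX_ju)_{i,j\le m},\qquad
\Delta_Hu=\sum_{j\le m}X_j^2u.
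\]
A function is $C^1_H$ if it is continuous with continuous horizontal gradient, and
$C^{1,1}_H$ if in addition $D_h^2u$ is locally bounded. In the latter case,
integration along a geodesic gives, locally,
\begin{equation}\label{eq:taylor}
|u(xy)-u(x)-\langle\nabla_hu(x),y'\rangle|\le\|D_h^2u\|_\infty\,d(y)^2.
\end{equation}
The words Lipschitz, semiconvex and $C^k$, without subscript, refer to the
Euclidean structure. A $C^1$ hypersurface is \emph{noncharacteristic} if at each of
its points some $X_j$, $j\le m$, is transversal to it. Suprema of measurable
functions are essential suprema.

For $\xi\in\R^n$ the right invariant field $Y_\xi$ is defined by
$Y_\xi u(x)=\frac d{dt}u((t\xi)x)|_{t=0}$, and $Y_j=Y_{e_j}$. These fields are
divergence free and commute with $\Delta_H$. Both $X_j$ and $Y_j$ have the form
\begin{equation}\label{eq:fields}
\partial_j+\sum_{d_l>d_j}a_{jl}\,\partial_l,
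\end{equation}
where $a_{jl}$ is a homogeneous polynomial of degree $d_l-d_j$. We have
$\Delta_H|x'|^2=2m$, and $\Delta_Hx_l=0$ if $d_l\le2$.

We use freely the standard theory of $\Delta_H$ in \cite{Fol75,BLU07}: interior
estimates, the maximum principles, and the Liouville theorem for functions of
polynomial growth. We also recall that a continuous function which satisfies the
comparison principle with harmonic functions is subharmonic in the sense of
distributions \cite[Chapter~8]{BLU07}.

Let $\Gamma>0$ be the fundamental solution, homogeneous of degree $2-Q$, and let
$d_G=\Gamma^{1/(2-Q)}$. Choose a smooth convex function $\vartheta$ which vanishes on
$(-\infty,t_0]$ and has slope one near $+\infty$. For large $t_0$, the function
$G=\vartheta(\Gamma)\ge0$ has compact support in $B_1$. Then $\Delta_HG$ equals $K$
minus the Dirac mass at the origin, where
$K=\vartheta''(\Gamma)|\nabla_h\Gamma|^2\in C_c^\infty(B_1)$ is nonnegative and has
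integral one. This gives the mean value formula
\begin{equation}\label{eq:mv}
\int v(x\delta_ry)K(y)\,dy=v(x)+r^2\int(\Delta_Hv)(x\delta_ry)G(y)\,dy.
\end{equation}

\begin{prop}\label{prop:harnack}
There exist $q>1$ and $C>0$, depending only on $\G$, with the following property.
Let $v$ be bounded, let $a\ge0$, and let $\Delta_Hv\ge-a$ in $B_{2r}(x)$. Setting
$\mu(\rho)=\sup_{B_\rho(x)}v$, we have
\begin{gather}
\mu(r)\le C\fint_{B_{2r}(x)}v^++Car^2,\label{eq:locmax}\\
\Big(\fint_{B_r(x)}(\mu(2r)-v)^q\Big)^{1/q}\le C\big(\mu(2r)-\mu(r)+ar^2\big).
\label{eq:wh}
\end{gather}
\end{prop}

The first inequality follows from \eqref{eq:mv}. The second is the weak Harnack
inequality for the nonnegative superharmonic function
$\mu(2r)-v(y)+a(4r^2-|y'-x'|^2)/2m$. It holds for every $q<Q/(Q-2)$, by the Riesz
representation and Harnack's inequality; see \cite[Chapters~5 and~9]{BLU07} and
\cite{TW02}.

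We need two further results on the linear theory. The first is a special case of
regularity up to a smooth noncharacteristic boundary; see also
\cite[Section~3]{BGM19}.

\begin{thm}[\cite{KN65,Der71}]\label{thm:KN}
Let $w\in C(B_{1/2})$ be bounded, harmonic where $x_\nu>0$ and zero where
$x_\nu\le0$. Then $w$ is smooth in $B_{1/4}\cap\{x_\nu\ge0\}$, and its $C^k$ norm
there is at most $C(\G,\nu,k)\sup|w|$.
\end{thm}

\begin{thm}[Whitney extension, \cite{FSS03,VP06}]\label{thm:whitney}
Let $E\subset\G$ be compact and let $L:E\to\R^m$ be continuous, with
$\langle L(y),z'-y'\rangle=o(d(y,z))$ uniformly for $y,z\in E$. Then there exists
$\Phi\in C^1_H(\G)$ such that $\Phi=0$ and $\nabla_h\Phi=L$ on $E$.
\end{thm}

From now on $f$ is smooth and positive. Locally it is the restriction of a test
function, whose convolution with $\Gamma$ is smooth. Thus the main theorem of
\cite{MM22} takes the following form.

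\begin{thm}[\cite{MM22}]\label{thm:MM}
A bounded solution to \eqref{eq:main} in $B_2$ has a $C^{1,1}_H$ representative, and
$\|D_h^2u\|_{L^\infty(B_{1/4})}\le C(\|u\|_{L^\infty(B_2)}+\|f\|_{C^N(B_2)})$, where
$C$ and $N$ depend only on $\G$.
\end{thm}

By scaling, a global solution has bounded horizontal Hessian. The horizontal
gradient of a Sobolev function vanishes a.e.\ on each of its level sets. Hence
$\{u=0\}\setminus\Lambda$ is negligible and $\Delta_Hu=f\chi_\Omega$. In particular,
$u$ is smooth outside $F$, and $0\le\Delta_Hu\le f$.

\section{Preparatory results}\label{sec:prep}

We begin with nondegeneracy, whose proof is the usual one; compare
\cite{DGS03,PSU12}.

\begin{lem}[Nondegeneracy]\label{lem:nondeg}
Let $u$ solve \eqref{eq:main} in $B_r(y)$ with $f\ge f_0>0$. There is $c=c(\G)>0$
such that $\sup_{B_r(y)}u\ge cf_0r^2$ if $y\in F$, and
$\sup_{B_r(y)}|u|\ge cf_0r^2$ if $y\in\overline\Omega$.
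\end{lem}

\begin{proof}
Let $y\in F$ and $\rho=r/2$. There is $z\in B_\rho(y)$ with $u(z)>0$. Otherwise the
subharmonic function $u$ would have a local maximum at $y$, and would vanish near
$y$. For small $c$, the function
$u(x)-cf_0\rho^2|\delta_{1/\rho}(z^{-1}x)|^2$ is strictly subharmonic in
$\{u>0\}\cap B_\rho(z)$. It is positive at $z$ and nonpositive where $u\le0$. Its
maximum over $\overline{B_\rho(z)}$ is therefore attained on the boundary, which
gives the first claim. If $y\in\overline\Omega$, then either $B_\rho(y)$ meets $F$,
and we use the first claim, or $B_\rho(y)\subset\Omega$, and we use \eqref{eq:mv}.
\end{proof}

Suppose that $|D_h^2u|\le M$ and $f\ge1/M$. By \eqref{eq:taylor} we have, locally,
$|u|\le M\,d(\cdot,\Lambda)^2$. Together with Lemma~\ref{lem:nondeg}, this shows
that $F$ is \emph{porous}: each ball $B_r(x)$ well inside the domain contains a ball
of radius $cr$ at distance at least $cr$ from $F$, where $c=c(\G,M)$. Consequently
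$|F|=0$.

\begin{defn}
A \emph{normalized sequence} consists of solutions $u_i$ to \eqref{eq:main} in
$B_{R_i}$, with right hand sides $f_i$, such that $R_i\to\infty$, the $D_h^2u_i$ are
uniformly bounded, $f_i\to1$ in $C^\infty_{\rm loc}$, and $u_i$ converges locally
uniformly.
\end{defn}

For instance, if $x_i\in\Lambda$ stays in a compact subset of $U$ and $r_i\to0$, then
$u_{x_i,r_i}$ has a normalized subsequence.

\begin{lem}\label{lem:limit}
The limit $u_\infty$ of a normalized sequence is a global solution. The horizontal
gradients converge locally uniformly, and $u_i\to u_\infty$ in
$C^\infty_{\rm loc}(\Omega(u_\infty))$. On each compact subset of
$\inte\Lambda(u_\infty)$ we have $u_i=0$ for large $i$. Limits of points of $F(u_i)$
belong to $F(u_\infty)$.
\end{lem}

\begin{proof}
The gradients converge by the Arzel\`a--Ascoli theorem. Thus compact subsets of
$\Omega(u_\infty)$ are eventually contained in $\Omega(u_i)$. Interior estimates give
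smooth convergence and $\Delta_Hu_\infty=1$ there. Since $D_h^2u_\infty$ is bounded,
it vanishes a.e.\ on $\{u_\infty=0\}$, so $u_\infty$ is a global solution. The last
two claims follow from Lemma~\ref{lem:nondeg}.
\end{proof}

The next lemma replaces the comparison principle. Its content is at free boundary
points, where the test function may well change sign.

\begin{lem}[Touching from above]\label{lem:touch}
Let $u$ solve \eqref{eq:main} near $y\in\overline\Omega$. Let $\phi$ be $C^{1,1}_H$
near $y$, with $\Delta_H\phi\le f-\eta$ a.e.\ for some $\eta>0$. Then $u-\phi$ does
not have a local maximum at $y$.
\end{lem}

\begin{proof}
Suppose it does. Adding a constant to $\phi$, we may assume that $w=\phi-u\ge0$ in a
small ball $B_r(y)$ and $w(y)=0$. In $\Omega\cap B_r(y)$ we have
$\Delta_Hw\le-\eta$. By \eqref{eq:mv} this excludes $y\in\Omega$, so $y\in F$. We
claim that there is $\gamma>0$ such that
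\begin{equation}\label{eq:gain}
w\ge j\gamma\,u\quad\text{in }B_{2^{-j}r}(y),\qquad j=0,1,2,\dots
\end{equation}
This is clear for $j=0$, and it always holds on $\Lambda$. Assume it for $j$, take
$x\in\Omega\cap B_{2^{-j-1}r}(y)$, and put $\rho=d(x,\Lambda)\le d(x,y)$. Then
$B_\rho(x)\subset\Omega\cap B_{2^{-j}r}(y)$. In this ball $w-j\gamma u$ is
nonnegative and has sub-Laplacian at most $-\eta$. With $M$ a local bound for
$|D_h^2u|$, formulas \eqref{eq:mv} and \eqref{eq:taylor} give
\[
w(x)-j\gamma u(x)\ge c\eta\rho^2\ge\frac{c\eta}M\,u(x).
\]
Thus \eqref{eq:gain} holds with $\gamma=c\eta/M$.

Since $w$ has a minimum at $y$, we have $\nabla_hw(y)=0$ and so
$w\le C\,d(\cdot,y)^2$. Taking the supremum in \eqref{eq:gain} and using
Lemma~\ref{lem:nondeg}, we find that $j\gamma$ is bounded independently of $j$. This
is a contradiction.
\end{proof}

Let $\D$ be one of the operators $Y_\xi$ or $-Y_\xi^2$. We define
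\[
v_\D=(\D u)^+
\]
pointwise outside the negligible set $F$. Note that $v_\D=0$ a.e.\ in $\Lambda$.

\begin{prop}[Euclidean estimates]\label{prop:sub}
Let $u$ solve \eqref{eq:main} in $B_4$, with $|u|+|D_h^2u|\le M$, $f\ge1/M$ and
$\|f\|_{C^N}\le M$, where $N=N(\G)$ is large enough. Then $u$ is Lipschitz and
semiconvex near the origin, with constants depending only on $\G$ and $M$. For
$|\xi|\le1$ and $\D=Y_\xi$ or $\D=-Y_\xi^2$, we have
\begin{equation}\label{eq:sub}
v_\D\le C(\G,M),\qquad\D u\le v_\D,\qquad
\Delta_Hv_\D\ge-8\|\D f\|_{L^\infty(B_3)}
\end{equation}
in the sense of distributions in $B_1$.
\end{prop}

\begin{proof}
Put $Y=Y_\xi$, $u_t(x)=u((t\xi)x)$ and $f_t(x)=f((t\xi)x)$. Then $u_t$ solves
\eqref{eq:main} with right hand side $f_t$. Let $s>0$ be so small that
$(t\xi)B_2\subset B_3$ for $0\le t\le s$. For $j=1,2$ we define on $B_2$ the
continuous functions
\[
E^j_s=\max_{0\le t\le s}\,(u_t-\ell^j_t)\ge0,\qquad
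\ell^1_t=u,\qquad\ell^2_t=\Big(1-\frac ts\Big)u+\frac ts\,u_s.
\]

\emph{Step 1.} We show that $\Delta_HE^j_s\ge-a$, where
$a=s^j\|Y^jf\|_{L^\infty(B_3)}$. It suffices to prove that $E^j_s-\psi$ has no local
maximum at $x$ when $\psi$ is smooth and $\Delta_H\psi(x)<-a$. Indeed, this implies
that $E^j_s+a|x'|^2/2m$ satisfies the comparison principle with harmonic functions.

Suppose that there is such a maximum. If $E^j_s(x)=0$, then $\psi$ has a local
minimum at $x$, which is impossible. So $E^j_s(x)>0$. Let $t$ be the smallest
parameter at which the maximum defining $E^j_s(x)$ is attained. Then $t>0$, and
$t<s$ if $j=2$.

We claim that $(t\xi)x\in\overline\Omega$. Otherwise $u_\tau(x)=0$ for $\tau$ near
$t$. Then $\tau\mapsto u_\tau(x)-\ell^j_\tau(x)$ is constant near $t$: this is clear
for $j=1$, and for $j=2$ it is an affine function with an interior maximum. This
contradicts the minimality of $t$.

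Now $u_t-(\ell^j_t+\psi)$ has a local maximum at $x$. Since $\Delta_Hu\le f$ and
$\Delta_Hu_s\le f_s$, Taylor's formula gives $\Delta_H\ell^j_t\le f_t+a$. Hence
$\Delta_H(\ell^j_t+\psi)\le f_t-\eta$ near $x$ for some $\eta>0$. This contradicts
Lemma~\ref{lem:touch} for the solution $u_t$.

\emph{Step 2.} We show that $v=s^{-j}E^j_s\le C$ in $B_1$, uniformly in $s$. Let
$x\in B_2\setminus F$ and $\rho=\min\{1,d(x,F)\}$. In $B_\rho(x)$ either $u=0$ or
$\Delta_Hu=f$. Interior estimates give $|Y^ju|\le C\rho^{-2\iota}$ in
$B_{\rho/2}(x)$. If $s\le c\rho^\iota$, then by \eqref{eq:dist} the points $(t\xi)x$,
$0\le t\le s$, lie in this ball. If $s>c\rho^\iota$, we use $E^j_s\le2M$. In both
cases
\[
v(x)\le C\rho^{-2\iota}.
\]
By porosity, whenever $B_{2r}(x)\subset B_2$ we have $v\le Cr^{-2\iota}$ on a fixed
proportion of $B_r(x)$. Step~1 and \eqref{eq:wh} then give
\[
\sup_{B_r(x)}v\le(1-c)\sup_{B_{2r}(x)}v+Cr^{-2\iota}.
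\]
Therefore $\sup_{B_R}v\le(1-c)\sup_{B_{R'}}v+C(R'-R)^{-2\iota}$ for
$1\le R<R'\le2$. As $v$ is bounded in $B_2$, the standard iteration lemma
\cite[Lemma~6.1]{Giu03} proves the claim.

\emph{Step 3.} The bound $E^1_s\le Cs$, for all $|\xi|\le1$, shows that $u$ is
Lipschitz. Given two nearby points $x\pm h$, put $\zeta=(x+h)(x-h)^{-1}$. Then
$|\zeta|\le C|h|$ and $(\zeta/2)(x-h)=x+O(|h|^2)$. The bound $E^2_s\le Cs^2$ with
$s=|\zeta|$ and $\xi=\zeta/s$ now yields
\[
2u(x)\le u(x+h)+u(x-h)+C|h|^2,
\]
which is semiconvexity.

Outside $F$ we have $E^1_s/s\to(Yu)^+$ and $8E^2_s/s^2\to(Y^2u)^-$ as $s\to0$.
Dominated convergence gives the first and third inequalities in \eqref{eq:sub}. The
second is the limit of $u_s-u\le E^1_s$, or of
$u_{s/2}-\frac12(u+u_s)\le E^2_s$, after division by $s^j$.
\end{proof}

Left translations and dilations carry right invariant fields to right invariant
fields. So Proposition~\ref{prop:sub} applies locally to every solution, and
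uniformly on bounded sets along a normalized sequence. In particular, the first
assertion of Theorem~\ref{thm:main} is proved.

\section{Proof of the classification of global solutions}\label{sec:global}

In this section $\D$ denotes one of the operators
\begin{equation}\label{eq:D}
Y_\xi\ \text{ with }\xi\in V_2,\qquad-Y_\xi^2\ \text{ with }\xi\in V_1,
\qquad|\xi|=1.
\end{equation}
They are homogeneous of degree two, so $\D p$ is constant when $p$ is a polynomial
of degree two. The following lemma says that a solution close to a polynomial with
$\D p>0$ cannot develop a coincidence set at any smaller scale.

\begin{lem}\label{lem:rigid}
Let a normalized sequence $u_i$ converge to a polynomial $p$ of degree two with
$\D p=\mu>0$. Then $0\notin\inte\Lambda(u_i)$ for large $i$.
\end{lem}

\begin{proof}
We omit the index $i$ and write $v=v_\D$. For $r>0$ set
$K_r=r^{-Q}K\circ\delta_{1/r}$ and $G_r=r^{2-Q}G\circ\delta_{1/r}$. For $r_k=2^{-k}$,
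define
\[
M_k=\sup_{B_{r_k}}v,\qquad A_k=\langle\D u,K_{r_k}\rangle,\qquad
\theta_k=\frac{|\Lambda\cap B_{r_k}|}{|B_{r_k}|}.
\]
By \eqref{eq:sub} we have $A_k\le M_k$. As $i\to\infty$ we have $A_0\to\mu$. The set
$\Lambda(p)$ is negligible, so $v\to\mu$ a.e.\ and boundedly, by
Lemma~\ref{lem:limit} and Proposition~\ref{prop:sub}. Applying \eqref{eq:locmax} to
$v-\mu$, we get $\limsup M_{-1}\le\mu$. Hence there is $\eta=\eta_i\to0$ such that,
in $B_2$,
\[
|M_{-1}-\mu|\le\eta,\qquad|A_0-\mu|\le\eta,\qquad|\nabla_hf|\le\eta,\qquad
\Delta_Hv\ge-\eta.
\]

The function $G_{1/2}-G$ is constant near the origin, so it belongs to
$C_c^\infty(B_1)$. Let $\Phi=\D^*(G_{1/2}-G)$, which has integral zero. Since
$K_{r/2}-K_r=\Delta_H(G_{r/2}-G_r)$ and $\D$ commutes with $\Delta_H$, we have
\[
A_{k+1}-A_k=\int\big((f\chi_\Omega)(\delta_{r_k}y)-f(0)\big)\Phi(y)\,dy.
\]
Consequently
\begin{equation}\label{eq:slow}
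|A_{k+1}-A_k|\le C\theta_k+C\eta r_k.
\end{equation}
On the other hand, $v$ vanishes a.e.\ in $\Lambda$, so \eqref{eq:wh} gives
\begin{equation}\label{eq:fast}
M_{k-1}\,\theta_k^{1/q}\le C(M_{k-1}-M_k+\eta r_k^2),\qquad k\ge0.
\end{equation}

We prove by induction that $M_{-1}-M_k\le L\eta$ for all $k\ge0$, for a fixed $L$ and
small $\eta$. For $k=0$ this follows from $M_0\ge A_0$, if $L\ge2$. Assume it for
$k$. Then $M_j\ge\mu/2$ for $j\le k$. Since $q>1$, inequality \eqref{eq:fast} yields
\[
\sum_{j=0}^k\theta_j\le C_\mu\Big(\sum_{j=0}^k(M_{j-1}-M_j+\eta r_j^2)\Big)^q
\le C_\mu(L+2)^q\eta^q.
\]
By \eqref{eq:slow},
\[
M_{-1}-M_{k+1}\le M_{-1}-A_{k+1}\le C_1\eta+CC_\mu(L+2)^q\eta^q,
\]
where $C_1\ge2$ does not depend on $L$. We take $L=C_1+1$, and the induction closes
when $\eta$ is small. Thus $M_k\ge\mu/2$ for all $k$, and $u$ does not vanish in any
neighborhood of the origin.
\end{proof}

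\begin{prop}\label{prop:vanish}
Let $\D$ be as in \eqref{eq:D}.
\begin{enumerate}
\item If $u$ solves \eqref{eq:main} near $0\in\overline{\inte\Lambda}$, then
$\sup_{B_r}v_\D\to0$ as $r\to0$.
\item If $u$ is a global solution and $0\in\inte\Lambda$, then $v_\D=0$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $f(0)=1$. By homogeneity, the function $v_\D$ associated with $u_{0,r}$
is $v_\D\circ\delta_r$. In case (2), Proposition~\ref{prop:sub} applies uniformly to
all $u_{0,r}$, so $v_\D$ is bounded and subharmonic in $\G$.

We let $r\to0$ in case (1) and $r\to\infty$ in case (2). In both cases the monotone
quantity $\sup_{B_r}v_\D$ has a finite limit $\mu$. By \eqref{eq:wh},
$v_\D\circ\delta_r\to\mu$ in $L^1_{\rm loc}$.

Suppose that $\mu>0$. Since $v_\D=0$ a.e.\ in $\Lambda$, we have
$|\Lambda(u_{0,r})\cap B_R|\to0$ for each $R$. So a normalized sequence $u_{0,r_i}$
converges to a function $p$ with $\Delta_Hp=1$, which is a polynomial of degree two
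by the Liouville theorem. Smooth convergence in $\Omega(p)$ gives $\D p=\mu$. In case
(2) this contradicts Lemma~\ref{lem:rigid}. In case (1) we choose
$x_i\in\inte\Lambda$ with $d(x_i)/r_i\to0$. Then $u_{x_i,r_i}\to p$ as well, and we
reach the same contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
If $\inte\Lambda$ is empty, then $\Lambda=F$ is negligible. So $\Delta_Hu=1$, and $u$
is a polynomial of degree two.

Otherwise, after a left translation, $0\in\inte\Lambda$.
Proposition~\ref{prop:vanish}, applied to $\pm Y_l$, gives $Y_lu=0$ when $d_l=2$.
When $d_l\ge3$, Proposition~\ref{prop:sub} for $u_{0,r}$ gives
$|Y_lu|\le Cr^{2-d_l}$ in $B_r$. Letting $r\to\infty$, we find $Y_lu=0$ again. By
\eqref{eq:fields}, $u(x)=V(x')$ for some $V$. For $\xi\in V_1$ we have
$\partial_\xi^2V=Y_\xi^2u\ge0$, by Proposition~\ref{prop:vanish} and \eqref{eq:sub}.
So $V$ is convex. It vanishes on an open set, hence it is nonnegative.
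\end{proof}

As a consequence, Newton's theorem on the potential of an ellipsoid has no
noncommutative analogue.

\begin{cor}
Let $\iota\ge2$ and let $E$ be bounded with $|E|>0$. Then $\chi_E*\Gamma$ does not
agree on $E$ with a polynomial of degree at most two.
\end{cor}

\begin{proof}
If $P$ is such a polynomial, then $u=\chi_E*\Gamma-P$ satisfies $\Delta_Hu=0$ a.e.\
in $E$. Hence $\Delta_HP=-1$ and $\Delta_Hu=1-\chi_E$. So $u$ is a global solution
whose zero set is $E$ up to a negligible set. This contradicts
Theorem~\ref{thm:global}.
\end{proof}

\section{Proof of smoothness near regular points}\label{sec:reg}

We define $\cR$ as the set of points of $F$ at which \emph{some} blow-up has the form
$h_\nu$, and we put $\Sigma=F\setminus\cR$. In this section $\nu$ is fixed, and
constants may depend on it. We first show that a solution close to $h_\nu$ does not
change sign.

\begin{lem}\label{lem:sign}
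If a normalized sequence $u_i$ converges to $h_\nu$, then for each $R$ we have
$u_i\ge0$ in $B_R$ for large $i$.
\end{lem}

\begin{proof}
By rescaling, it suffices to prove this for one geometric radius $R$. Let $Y=Y_\nu$.
In $B_1$ we have $Yh_\nu-h_\nu\ge0$. The functions $(Yu_i)^-$ tend to zero a.e., hence
uniformly in $B_1$, by \eqref{eq:sub} and \eqref{eq:locmax}. Where $x_\nu$ is small or
negative, $u_i$ is small. Elsewhere the convergence is smooth. It follows that
\begin{equation}\label{eq:dir}
Yu_i-u_i\ge-\eta_i\quad\text{a.e.\ in }B_1,\qquad\eta_i\to0.
\end{equation}

Fix $s\in(0,1/2)$ such that $(-t\nu)\overline{B_{1/2}}\subset B_1$ for $0\le t\le s$.
Given $y\in B_{s/2}$, put $\psi(x)=\gamma|x-y|^2$, where the geometric constant
$\gamma>0$ is so small that $\Delta_H\psi\le1/4$ in $B_1$. We omit the index $i$ and
consider
\[
\Theta(x,t)=e^tu((-t\nu)x)-u(x)-t\psi(x),\qquad
(x,t)\in\overline{B_{1/2}}\times[0,s].
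\]
We have $\Theta(x,0)=0$. On $\partial B_{1/2}$ we have $\psi\ge c>0$, so
\eqref{eq:dir} gives $\Theta\le(e^s\eta_i-c)t\le0$ there, for large $i$.

Suppose that $\Theta$ has a positive maximum, and choose a maximum point $(x,t)$ with
$t$ minimal. Then $t>0$ and $x\in B_{1/2}$. If $(-t\nu)x\in\inte\Lambda$, then for
$\tau$ slightly smaller than $t$ we have
$\Theta(x,\tau)=-u(x)-\tau\psi(x)\ge\Theta(x,t)$, against minimality. So
$(-t\nu)x\in\overline\Omega$. The function $u((-t\nu)\,\cdot)-\phi$, with
$\phi=e^{-t}(u+t\psi)$, has a local maximum at $x$. Since $f_i\to1$ in $C^1$, for
large $i$ we have
\[
e^t\Delta_H\phi\le f+\frac t4,\qquad e^tf((-t\nu)\,\cdot)\ge f+\frac t2.
\]
This contradicts Lemma~\ref{lem:touch}.

Thus $\Theta(y,s)\le0$, that is, $u(y)\ge e^su((-s\nu)y)$. The point $(-s\nu)y$ lies
in $\overline{B_1}\cap\{x_\nu\le-s/2\}$, where $u$ vanishes for large $i$ by
Lemma~\ref{lem:limit}.
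\end{proof}

We now approximate $u$ to any order by functions $\frac12P_+^2$, with $P$ a
polynomial. Fix $k\ge1$. Let $\cP_k$ be the space of polynomials of degree at most
$k$, and let $|P|$ be the largest modulus of a coefficient of $P$. For a smooth
function $g$, let $T_kg\in\cP_k$ be its Taylor series at the origin, truncated at
degree $k$. Then $|g-T_kg|\le C\|g\|_{C^{k+1}}d^{k+1}$ in $B_1$. We define
\[
\cT:\cP_k\to\cP_{k-1},\qquad\cT(P)=T_{k-1}\Delta_H(P^2/2),
\]
and we call $P$ \emph{adapted to $f$} if $\cT(P)=T_{k-1}f$.

\begin{lem}\label{lem:adapted}
If $P\in\cP_k$ is close to $x_\nu$ and $g\in\cP_{k-1}$ is close to $1$, then there is
$P'\in\cP_k$ with $\cT(P')=g$ and $|P'-P|\le C|g-\cT(P)|$.
\end{lem}

\begin{proof}
We have $\cT(x_\nu)=1$, and the differential of $\cT$ at $x_\nu$ is
$\hat P\mapsto\Delta_H(x_\nu\hat P)$. By the implicit function theorem, it suffices
to show that this is onto. If $a\ge2$ and the polynomial $W$ is not divisible by
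$x_\nu$, then
\[
\Delta_H(x_\nu^aW)=a(a-1)x_\nu^{a-2}W
+2ax_\nu^{a-1}\langle\nu,\nabla_hW\rangle+x_\nu^a\Delta_HW\ne0.
\]
So the linear map $W\mapsto\Delta_H(x_\nu^2W)$ of $\cP_{k-1}$ into itself is
injective, hence onto.
\end{proof}

\begin{lem}\label{lem:step}
There exist $\rho\in(0,1/4)$ and $C_0,\kappa>0$, depending on $\G,\nu,k$, with the
following property. Let $u\ge0$ solve \eqref{eq:main} in $B_1$, let $P\in\cP_k$ be
adapted to $f$, and let $0<\ep\le\kappa$. Assume that $|P-x_\nu|\le\kappa$ and that
\[
|u-\tfrac12P_+^2|\le\ep,\qquad|\Delta_H(P^2/2)-f|\le\kappa\ep\qquad\text{in }B_1.
\]
Then there is $P'\in\cP_k$ adapted to $f$ such that $|P'-P|\le C_0\ep$ and
$|u-\frac12(P')_+^2|\le\rho^{k+3/2}\ep$ in $B_\rho$.
\end{lem}

\begin{proof}
The constants $\rho$ and $C_0$ are chosen below. If no $\kappa$ works, there are
counterexamples $u_i,f_i,P_i,\ep_i$ with $\kappa_i\to0$. Put
\[
w_i=\frac{u_i-\frac12(P_i)_+^2}{\ep_i},\qquad|w_i|\le1.
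\]
Where $w_i>0$ we have $u_i>0$, and where $w_i<0$ we have $P_i>0$, because $u_i\ge0$.
Kato's inequality therefore gives $\Delta_H|w_i|\ge-\kappa_i$.

Let $\eta>0$. For large $i$ we have $|\Delta_Hw_i|\le\kappa_i$ in
$B_1\cap\{x_\nu>\eta\}$. By Lemma~\ref{lem:nondeg}, we also have $w_i=0$ in
$B_{7/8}\cap\{x_\nu<-\eta\}$. If $y\in B_{3/4}$, $y_\nu=0$ and $r<1/16$ is fixed, then
\eqref{eq:wh} gives, uniformly in $y$,
\[
\sup_{B_r(y)}|w_i|\le(1-c)\sup_{B_{2r}(y)}|w_i|+o(1).
\]
Iterating, $\sup_{B_r(y)}|w_i|\le Cr^\alpha+o(1)$ for some $\alpha>0$. Together with
interior estimates, this shows that a subsequence of $w_i$ converges uniformly in
$B_{1/2}$ to a function $w$ as in Theorem~\ref{thm:KN}.

The Taylor polynomial of degree $k+1$ of $w$, taken from the side $x_\nu\ge0$, has the
form $x_\nu\hat P$ with $\hat P\in\cP_k$. It satisfies
\[
\Delta_H(x_\nu\hat P)=0,\qquad|\hat P|\le C,\qquad
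|w-(x_\nu)_+\hat P|\le Cd^{k+2}\ \text{ in }B_{1/4},
\]
with $C=C(\G,\nu,k)$. We choose $C_0=C+1$ and $\rho$ with $C\rho^{1/2}\le1/2$. Since
$P_i\to x_\nu$,
\[
\cT(P_i+\ep_i\hat P)-\cT(P_i)=\ep_iT_{k-1}\Delta_H(P_i\hat P)+O(\ep_i^2)=o(\ep_i).
\]
Lemma~\ref{lem:adapted} provides $P_i'=P_i+\ep_i\hat P+o(\ep_i)$ adapted to $f_i$.
Then $(u_i-\frac12(P_i')_+^2)/\ep_i$ converges uniformly in $B_\rho$ to
$w-(x_\nu)_+\hat P$. So $P_i'$ satisfies the conclusion for large $i$, a
contradiction.
\end{proof}

We shall use the following remark twice. Let $z\in F$, and suppose that $f\ge1/2$,
$|\nabla_hP|\le2$ and $|u-\frac12P_+^2|\le\sigma$ in $B_r(z)$, where $\sigma/r^2$ is
small. Then
\begin{equation}\label{eq:sqrt}
|P(z)|\le C\sqrt\sigma.
\end{equation}
Indeed, $u(z)=0$ gives $P(z)\le\sqrt{2\sigma}$. If $P(z)\le-2t$ with $0<t\le r$, then
$P\le0$ in $B_t(z)$, and Lemma~\ref{lem:nondeg} gives $ct^2\le\sigma$.

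\begin{prop}[Expansion at a flat point]\label{prop:expansion}
There exist $\ep_0,C>0$, depending on $\G,\nu,k$, such that the following holds for
$0<\ep\le\ep_0$. Let $u\ge0$ solve \eqref{eq:main} in $B_1$, with $0\in F$ and
\[
\|u-h_\nu\|_{L^\infty(B_1)}+\|f-1\|_{C^k(B_1)}\le\ep^2.
\]
Then there is $P\in\cP_k$ adapted to $f$ such that $P(0)=0$, $|P-x_\nu|\le C\ep$ and
\begin{equation}\label{eq:expansion}
|u-\tfrac12P_+^2|\le C\ep\,d^{k+3/2}\quad\text{in }B_1.
\end{equation}
\end{prop}

\begin{proof}
Let $r_j=\rho^j$. We construct polynomials $P_j\in\cP_k$ adapted to $f$ such that
\begin{equation}\label{eq:induct}
|u-\tfrac12(P_j)_+^2|\le\ep r_j^{k+3/2}\quad\text{in }B_{r_j},
\end{equation}
and such that the coefficients of degree $h$ of $P_{j+1}-P_j$ are bounded by
$C_0\ep r_j^{k+1/2-h}$. Lemma~\ref{lem:adapted} gives $P_0$ with
$|P_0-x_\nu|\le C\ep^2$, so \eqref{eq:induct} holds for $j=0$.

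Suppose that $P_0,\dots,P_j$ have been found. Summing a geometric series, we see that
$W=P_j-x_\nu$ satisfies $|W|\le C\ep$, with $C$ independent of $j$. With $r=r_j$, put
\[
\tilde u=r^{-2}u\circ\delta_r,\qquad\tilde f=f\circ\delta_r,\qquad
\tilde P=r^{-1}P_j\circ\delta_r,\qquad\tilde\ep=\ep r^{k-1/2}.
\]
Then $\tilde P$ is adapted to $\tilde f$, and
$|\tilde u-\frac12\tilde P_+^2|\le\tilde\ep$ in $B_1$. We have
$|\tilde P-\tilde P(0)-x_\nu|\le C\ep$, and \eqref{eq:sqrt} gives
$|\tilde P(0)|\le C\sqrt\ep$. Next,
\[
\Delta_H(P_j^2/2)-f=\Delta_H(x_\nu W)+g,\qquad g=\Delta_H(W^2/2)-(f-1).
\]
The first term on the right belongs to $\cP_{k-1}$, and $T_{k-1}$ annihilates the left
hand side. So the left hand side equals $g-T_{k-1}g$. In $B_r$ this is bounded by
$C\ep^2r^k\le\kappa\tilde\ep$, if $\ep_0$ is small. Thus Lemma~\ref{lem:step} applies
to $\tilde u$, and scaling back gives $P_{j+1}$.

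The $P_j$ converge to a polynomial $P$ adapted to $f$. We have $|P_j|\le Cr_j$ and
$|P-P_j|\le C\ep r_j^{k+1/2}$ pointwise in $B_{r_j}$. Hence $P(0)=0$, and
\eqref{eq:expansion} follows from \eqref{eq:induct}.
\end{proof}

\begin{thm}\label{thm:flat}
Let a normalized sequence $u_i$ converge to $h_\nu$, and let $l\ge1$. For large $i$,
every point of $F(u_i)\cap B_1$ is regular and has a unique blow-up. In a fixed
neighborhood of the origin, $F(u_i)$ is a noncharacteristic $C^l$ graph in the
direction $\nu$, with $u_i>0$ above it and $u_i=0$ below it.
\end{thm}

\begin{proof}
Take $k=2\iota(l+1)$ and a small $\ep$. For large $i$, the function $u=u_i$ is
nonnegative in $B_2$ by Lemma~\ref{lem:sign}. By Lemma~\ref{lem:limit}, $y_\nu$ is
uniformly small for $y\in F\cap B_1$. So Proposition~\ref{prop:expansion} applies to
each $u(y\,\cdot)$ and gives a polynomial $P_y$. As $P_y$ is adapted and $P_y(0)=0$, we
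have $|\nabla_hP_y(0)|^2=f(y)$. Thus \eqref{eq:expansion} shows that
$u_{y,r}\to h_{\nu(y)}$ as $r\to0$, where $\nu(y)$ is the direction of
$\nabla_hP_y(0)$.

Put $R_y(z)=P_y(y^{-1}z)$. This polynomial vanishes at $y$, and it differs from
$z_\nu-y_\nu$ by at most $C\ep$ in $C^{l+1}(B_1)$. Let $y,z\in F\cap B_{1/4}$ and
$r=d(y,z)$. We apply \eqref{eq:sqrt} to $R_y$ in $B_r(z)\subset B_{2r}(y)$, with
$\sigma=C\ep r^{k+3/2}$. In view of \eqref{eq:dist}, we obtain
\begin{equation}\label{eq:graph}
|R_y(z)|\le C\sqrt\ep\,r^{k/2}\le C\sqrt\ep\,|z-y|^{l+1}.
\end{equation}
In particular, $|z_\nu-y_\nu|\le\frac12|z-y|$ if $\ep$ is small.

Fix a Euclidean cylinder in $B_{1/4}$, centered at the origin, with axis $\nu$. For
large $i$ its top lies in $\Omega$ and its bottom in $\inte\Lambda$. So in this
cylinder $F$ is the graph of a Lipschitz function $\varphi$, with $u>0$ above and $u=0$
below. The sets $\{R_y=0\}$ are graphs of functions with uniformly bounded $C^{l+1}$
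norms. By \eqref{eq:graph}, $\varphi$ is approximated at each point by such a function,
with a uniform error of order $l+1$. The converse of Taylor's theorem gives
$\varphi\in C^l$. Finally, $F$ is tangent at $y$ to $\{R_y=0\}$ and
$\nabla_hR_y(y)\ne0$, so $F$ is noncharacteristic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Let $x\in\cR$ and $u_{x,r_i}\to h_\nu$. By Theorem~\ref{thm:flat}, the blow-up at $x$
is unique, and all free boundary points near $x$ are regular. Moreover, for each $l$,
the set $F$ is a noncharacteristic $C^l$ hypersurface near $x$, separating $\{u>0\}$
from $\{u=0\}$. Since $x\in\cR$ and $l$ are arbitrary, $\cR$ is of class $C^\infty$.
\end{proof}

\section{Proof of the structure of the singular set}\label{sec:sing}

We first identify the possible limits at singular points, allowing the center to move.

\begin{lem}\label{lem:poly}
Let $x_i\in\Sigma$ converge in $U$, let $r_i\to0$, and let
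$u_{x_i,r_i}\to u_\infty$. Then $u_\infty$ is a $2$-homogeneous polynomial with
$\Delta_Hu_\infty=1$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:limit}, $u_\infty$ is a global solution with $0\in F(u_\infty)$. If it
is a polynomial, the claim follows. Otherwise $u_\infty(y)=V(y')$ as in
Theorem~\ref{thm:global}. The convex set $\{V=0\}$ has positive density at the origin.
By Caffarelli's theorem \cite{Caf77,Caf98}, the blow-up of a nonnegative Euclidean
solution at such a point is a half-space solution. Hence
$u_{x_i,\rho_ir_i}\to h_\nu$ for some $\nu$, provided that $\rho_i\to0$ slowly enough.
Theorem~\ref{thm:flat} then gives $x_i\in\cR$ for large $i$, a contradiction.
\end{proof}

Our aim is to prove that for each $x_0\in\Sigma$ there is a polynomial $p_{x_0}$ with
\begin{equation}\label{eq:joint}
u_{x,r}\to p_{x_0}\qquad\text{as }(x,r)\to(x_0,0),\quad x\in\Sigma.
\end{equation}
If $x_0\notin\overline{\inte\Lambda}$, then $\Lambda$ is negligible near $x_0$. So $u$
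is smooth there, \eqref{eq:joint} is Taylor's formula, and \eqref{eq:dini} is trivial.
We therefore fix $x_0\in\Sigma\cap\overline{\inte\Lambda}$. In what follows,
$x\in\Sigma$ is close to $x_0$, the radius $r$ is small, and constants do not depend on
$x$ or $r$.

Put $w=u(x\,\cdot)/f(x)$ and $w_r=u_{x,r}$. We define
\[
\mu_x(r)=\sum_{d_l=2}\Big(\sup_{B_r}(Y_lw)^++\sup_{B_r}(Y_lw)^-\Big),\qquad
\beta_x(r)=\mu_x(2r)-\mu_x(r)+r.
\]
The coefficients of $X_l-Y_l$ and of $\partial_l-Y_l$ vanish at the origin, and $u$ is
Lipschitz. So Proposition~\ref{prop:vanish}, applied to $u(x_0\,\cdot)$, shows that
$\sup_{B_r(x_0)}|X_lu|\to0$ when $d_l=2$. By left invariance of $X_l$, it follows that
$\mu_x(r)\to0$ as $(x,r)\to(x_0,0)$. Since $\mu_x$ is nondecreasing, we obtain
\begin{equation}\label{eq:beta}
\int_0^{r_0}\beta_x(r)\,\frac{dr}r\le\mu_x(2r_0)+r_0\to0
\qquad\text{as }(x,r_0)\to(x_0,0).
\end{equation}

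If $d_l\ge3$, then $\partial_lw_r=O(r)$ in $B_1$. If $d_l=2$, then
$\partial_lw_r=(Y_lw)\circ\delta_r+O(r)$. Applying \eqref{eq:wh} to $(Y_lw)^\pm$, we find
constants $c_l=c_l(x,r)$, equal to zero when $d_l\ge3$, such that
\begin{equation}\label{eq:vert}
\sum_{l>m}\|\partial_lw_r-c_l\|_{L^1(B_1)}\le C\beta_x(r).
\end{equation}
We also see that the vertical derivatives of $w_r$ tend to zero as $(x,r)\to(x_0,0)$.
Let $\tau_x(r)$ be the distance in $L^\infty(B_1)$ from $w_r$ to the set of polynomials
$\frac12\langle Sy',y'\rangle$, with $S$ symmetric and $\tr S=1$. By
Lemma~\ref{lem:poly},
\begin{equation}\label{eq:tau}
\tau_x(r)\to0\qquad\text{as }(x,r)\to(x_0,0).
\end{equation}

Choose nonnegative test functions $\phi(y')=\varphi(|y'|^2/2)$ and $\zeta(y'')$, with
integral one and with $\varphi'\le0$. We require that $\phi\zeta$ be supported in $B_1$
and be bounded below by a positive constant in some ball $B_a$, $a<1$. We denote by
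$\nabla'$, $D'^2$ and $\Delta'$ the Euclidean operators in the variable $y'$, and we set
\[
A_x(r)=\int w_r\,(D'^2\phi)\,\zeta\,dy,\qquad\Lambda_r=\Lambda(w_r)\cap B_1,\qquad
\theta_x(r)=|\Lambda_r|.
\]
The symmetric matrix $A_x(r)$ is bounded, and it would equal $S$ if $w_r$ were
$\frac12\langle Sy',y'\rangle$. Since $w_r=0$ on $\Lambda_r$, we deduce that
\begin{equation}\label{eq:A}
|\tr A_x(r)-1|+\sup_{y\in\Lambda_r}|\langle A_x(r)y',y'\rangle|\le C\tau_x(r).
\end{equation}
Matrices are given the Frobenius norm.

\begin{prop}[Almost monotonicity]\label{prop:mono}
For every symmetric matrix $S\ge0$ with $\tr S\le1$, we have
\[
\frac r2\frac d{dr}|A_x(r)-S|^2\ge(1-\tr S)\int_{\Lambda_r}\phi\zeta\,dy
-C\tau_x(r)\theta_x(r)-C\beta_x(r).
\]
\end{prop}

\begin{proof}
We omit the subscript $x$. We have $r\partial_rw_r=Zw_r-2w_r$. By \eqref{eq:vert} and
$\int D'^2\phi\,dy'=0$, the vertical part of $Z$ contributes $O(\beta)$ to $rA'(r)$. Let
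$\Psi(y')$ be the compactly supported radial function with $\nabla'\Psi=y'\phi$.
Integration by parts gives
\begin{align*}
rA'(r)&=\int(y'\cdot\nabla'w_r-2w_r)(D'^2\phi)\,\zeta\,dy+O(\beta)\\
&=-\int w_r\,D'^2(y'\cdot\nabla'\phi+m\phi)\,\zeta\,dy+O(\beta)\\
&=-\big\langle\Delta'w_r,(D'^2\Psi)\,\zeta\big\rangle+O(\beta).
\end{align*}
The support of $\Psi$ is that of $\phi$, so the last test function is supported in
$B_1$.

By \eqref{eq:fields} we can write $\Delta_H-\Delta'=\sum_{l>m}L_l\partial_l$, where the
$L_l$ are differential operators with polynomial coefficients. This operator annihilates
$\sum_lc_ly_l$. Hence
\[
(\Delta_H-\Delta')w_r=\sum_{l>m}L_l(\partial_lw_r-c_l),
\]
and by \eqref{eq:vert} we may replace $\Delta'$ with $\Delta_H$, at the cost of another
$O(\beta)$. In $B_1$ we have $\Delta_Hw_r=1-\chi_{\Lambda_r}+O(r)$. Since
$\int D'^2\Psi\,dy'=0$ and $D'^2\Psi=\varphi I+\varphi'\,y'\otimes y'$, we arrive at
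\[
rA'(r)=\int_{\Lambda_r}(\varphi I+\varphi'\,y'\otimes y')\,\zeta\,dy+O(\beta).
\]
We take the scalar product with $A(r)-S$. The term $-\varphi'\langle Sy',y'\rangle$ is
nonnegative, and \eqref{eq:A} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Let $\tau(r_0)$ be the supremum of $\tau_x(r)$ over $x\in\Sigma\cap B_{r_0}(x_0)$ and
$r\le r_0$. By \eqref{eq:tau}, it tends to zero with $r_0$. Let
$x\in\Sigma\cap B_{r_0}(x_0)$.

We first take $S=0$ in Proposition~\ref{prop:mono}. We have
$\int_{\Lambda_r}\phi\zeta\,dy\ge c\,\theta_x(ar)$. Integrating with respect to $dr/r$
and using \eqref{eq:beta}, we get for $0<\rho<r_0$
\[
c\int_{a\rho}^{ar_0}\theta_x\,\frac{dr}r\le C+C\tau(r_0)\int_\rho^{r_0}\theta_x\,\frac{dr}r.
\]
The integral on the right exceeds the one on the left by at most $|B_1|\log(1/a)$. So
for small $r_0$ it can be absorbed, and
\begin{equation}\label{eq:theta}
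\int_0^{r_0}\theta_x(r)\,\frac{dr}r\le C.
\end{equation}
This proves \eqref{eq:dini}.

Next, choose $r_i\to0$ such that $u_{x_0,r_i}$ converges. By \eqref{eq:tau} the limit is
$p(y)=\frac12\langle Sy',y'\rangle$ with $\tr S=1$. By Proposition~\ref{prop:vanish} and
\eqref{eq:sub}, we have $Y_\xi^2p\ge0$ for $\xi\in V_1$, that is, $S\ge0$. We integrate
Proposition~\ref{prop:mono} with this matrix. For $r<r_i$ and
$x\in\Sigma\cap B_{r_i}(x_0)$, inequalities \eqref{eq:beta} and \eqref{eq:theta} give
\[
|A_x(r)-S|^2\le|A_x(r_i)-S|^2+C\tau(r_i)+C\big(\mu_x(2r_i)+r_i\big).
\]
For fixed $i$, the matrix $A_x(r_i)$ is continuous in $x$, and $A_{x_0}(r_i)\to S$. We
let first $(x,r)\to(x_0,0)$ and then $i\to\infty$. It follows that $A_x(r)\to S$ as
$(x,r)\to(x_0,0)$. Together with \eqref{eq:tau} and Lemma~\ref{lem:poly}, this proves
\eqref{eq:joint} with $p_{x_0}=p$.

Thus \eqref{eq:joint} holds at every point of $\Sigma$. It implies both the uniqueness of
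the blow-up and the continuity of $x\mapsto p_x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
The set $\Sigma$ is closed in $U$. Let $E$ be its intersection with a small closed ball
around $x$. By \eqref{eq:joint} and compactness, $\nabla_hu_{y,r}\to\nabla_hp_y$ in
$B_2$ as $r\to0$, uniformly for $y\in E$. Since $\nabla_hu=0$ on $E$, we get
\begin{equation}\label{eq:whit}
|\nabla_hp_y(y^{-1}z)|=o(d(y,z))\qquad\text{uniformly for }y,z\in E.
\end{equation}
Each $X_jp_y$, $j\le m$, is $1$-homogeneous. So
$X_jp_y(y^{-1}z)=\langle L_j(y),z'-y'\rangle$, where $L_j(y)=\nabla_hX_jp_y$ is
continuous in $y$. Theorem~\ref{thm:whitney} gives functions $\Phi_j\in C^1_H(\G)$ with
$\Phi_j=0$ and $\nabla_h\Phi_j=L_j$ on $E$. The $L_j(x)$ are the columns of
$D_h^2p_x$, whose trace is one. We select $k\ge1$ of them that are linearly independent.
The corresponding $\Phi_j$ form the required map.

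Shrinking $E$, we may assume that these $k$ vectors are uniformly independent on $E$. Let
$\ep>0$ and $y\in E$. By \eqref{eq:whit}, for all small $r$ the $\ep r$-neighborhood of
$E\cap B_r(y)$ has measure at most $C\ep^kr^Q$. So $E\cap B_r(y)$ is covered by
$C\ep^{k-Q}$ balls of radius $\ep r$ centered in $E$. Iterating, we find that the
dimension of $E$ is at most $Q-k+\log C/\log(1/\ep)$, and we let $\ep\to0$.
\end{proof}

\section{Proof of the stability of singularities}\label{sec:stable}

Regular points are noncharacteristic, and this restricts the topology of a free boundary
without singular points. The obstruction is familiar for smooth domains in the Heisenberg
group; see \cite[Section~2]{BGM19}. We use it by finding an open set of data for which a
part of the support of $u$ is contractible.

Note that Theorem~\ref{thm:stable} is not vacuous. The shell $D$ is regular for the
Dirichlet problem, with barriers $1-\Gamma$ and $\Gamma-R^{2-Q}$. So the classical
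obstacle problem in $D$ has a solution for all nonnegative continuous boundary values.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
We take $\lambda=\sigma R^Q$, with $\sigma\in(0,1)$ small and then $R$ large. Since
$0\le\Delta_Hu\le1$, comparison with $\lambda\Gamma+1$ and with
$\lambda\Gamma-CR^2+|x'|^2/2m$ gives
\[
\lambda\Gamma-CR^2\le u\le\lambda\Gamma+1\qquad\text{in }D.
\]
In particular, $u\le C\sigma R^2+1$ where $d_G\ge R/4$. By Lemma~\ref{lem:nondeg}, we can
fix $\sigma$ so that, for large $R$,
\[
u=0\qquad\text{in }\{R/3\le d_G\le2R/3\}.
\]
As $Q>2$, we have $u/\lambda\to\Gamma$ uniformly as $R\to\infty$. So $u>0$ in
$\{1\le d_G\le4\}$ for large $R$, and by interior estimates the convergence is $C^1$ near
$\{d_G=2\}$. Since $Z\Gamma=(2-Q)\Gamma$, we can fix $R$, independent of $u$, such that
$Zu<0$ on $\{d_G=2\}$.

Let $D'=\{2<d_G<R/2\}$. For $t>1$ close to $1$, the function
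$u^t=t^{-2}u\circ\delta_t$ is a nonnegative solution in $D'$, and $u^t\le u$ on
$\partial D'$. Where $u^t>u$, the difference $u^t-u$ is subharmonic. Hence $u^t\le u$ in
$D'$. It follows that the compact set
\[
W=\{d_G\le2\}\cup\overline{\{u>0\}\cap D'}
\]
satisfies $\delta_tW\subset W$ for $0<t\le1$. Thus $W$ is contractible, and its Euler
characteristic is one. Moreover, $\partial W\subset F\cap\overline{\inte\Lambda}$, so
$\Delta_Hu$ is discontinuous at every point of $\partial W$.

Suppose that all points of $\partial W$ are regular. By Theorem~\ref{thm:main}(1), $W$ is a
smooth compact manifold with noncharacteristic boundary. Let $\varrho$ be a smooth defining
function for $W$, negative in the interior, and consider the vector field
\[
\mathcal V=\sum_{j\le m}(X_j\varrho)X_j-\varrho X_n.
\]
Since $n>m$, it has no zeros in the interior of $W$. On $\partial W$ we have
$\mathcal V\varrho=|\nabla_h\varrho|^2>0$, so $\mathcal V$ points outward. By the
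Poincar\'e--Hopf theorem, the Euler characteristic of $W$ is zero. This contradiction shows
that $\partial W$ contains a singular point.
\end{proof}

\end{document}
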